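\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\noindent{\it Proof}.\,\,}
\newcommand{\ep}{\hfill$\Box$\vskip 0.08in}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Adapted Hardy spaces and sharp $L^p$ estimates for the wave equation on manifolds of bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
Let $M$ be a complete Riemannian manifold of dimension $n\ge2$ with bounded sectional curvature. Nothing is assumed about the derivatives of the curvature or the injectivity radius, so the calculus of Fourier integral operators gives no uniform information about waves on $M$.

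We prove that the wave propagators on $M$ nevertheless lose only $(n-1)|1/p-1/2|$ derivatives in $L^p$, for all $1<p<\infty$ and all times, with an endpoint estimate in a Hardy space adapted to the Laplacian. In particular, the Seeger--Sogge--Stein estimate holds for $C^{1,1}$ coefficients in every dimension and for every such $p$. We also show that it fails for $C^{1,\beta}$ coefficients, $\beta<1$.
\end{abstract}

\section{Introduction and statement of main results}

The sharp $L^p$ regularity of waves in $\RR^n$ was found in 1980 by J.\,Peral \cite{Pe} and A.\,Miyachi \cite{Mi}. They showed that for $1<p<\infty$ and $L=-\Delta$ the operators
\begin{equation}\label{W}
(1+L)^{-\sigma_p/2}\cos (t\sqrt L),\qquad (1+L)^{(1-\sigma_p)/2}\,\frac{\sin (t\sqrt L)}{\sqrt L},\qquad \sigma_p:=(n-1)\Big|\frac1p-\frac12\Big|,
\end{equation}
are bounded in $L^p$, and that $\sigma_p$ cannot be lowered. Following work of M.\,Beals \cite{Be}, A.\,Seeger, C.\,Sogge and E.M.\,Stein \cite{SSS} extended the result to smooth compact manifolds. Their proof rests on pointwise bounds for the kernels of Fourier integral operators. Its constants depend on the injectivity radius and on many derivatives of the curvature. Sharp results are also known on special noncompact manifolds, such as symmetric spaces of rank one \cite{Io}. Under a curvature bound alone, the finite propagation argument of \cite{CGT} requires more than $n|1/p-1/2|$ derivatives.

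For other basic estimates two derivatives of the metric are known to suffice. Strichartz estimates hold for $C^{1,1}$ coefficients (\cite{Sm2}, \cite{Ta}), and short time dispersive estimates hold on compact manifolds of bounded curvature \cite{CS}. It is natural to ask whether the same is true of (\ref{W}). The closest result known to us is due to A.\,Hassell and J.\,Rozendaal \cite{HR}. Using the Hardy spaces for Fourier integral operators of \cite{Sm1} and \cite{HPR}, they obtained the sharp loss for $C^{1,1}$ coefficients in $\RR^n$, for all $1<p<\infty$ if $n\le3$, and for $p$ in a smaller interval around $2$ if $n\ge4$. Lipschitz coefficients with a special commuting structure were treated in \cite{FP}; see \cite{Po} for a survey of the function spaces involved.

We answer the question in all dimensions and for all $p$, assuming only a bound on the curvature. Let $(M,g)$ be a smooth complete Riemannian manifold without boundary, of dimension $n\ge2$, and let $L=-\Delta$. Fix a large integer $N_0=N_0(n)$ and a real even Schwartz function $\Phi$ with ${\rm supp}\,\widehat\Phi\subset[-\frac12,\frac12]$, normalized so that
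\[
\Psi(\xi):=\xi^{2N_0}\Phi(\xi)^2\qquad\mbox{satisfies}\qquad\int_0^\infty\Psi(\xi)^3\,\frac{d\xi}{\xi}=1.
\]
The local square function associated to $L$ is
\begin{equation}\label{S}
Sf(x):=\left(\int_0^1\frac1{|B(x,s)|}\int_{B(x,s)}|\Psi(s\sqrt L)f(y)|^2\,dy\,\frac{ds}s\right)^{1/2},
\end{equation}
and the norm of the adapted local Hardy space is $\|f\|_{h^1_L}:=\|f\|_1+\|Sf\|_1$. We write ${\cal W}_p(t)$ for either of the operators in (\ref{W}).

\begin{theorem}\label{t1}
Suppose that the sectional curvatures of $M$ lie in $[-\kappa,\kappa]$, and let $T>0$. Then for $|t|\le T$ and $f\in L^2(M)$
\begin{align}
\|{\cal W}_p(t)f\|_{p}&\le C(n,p,\kappa,T)\,\|f\|_p,\qquad 1<p<\infty,\label{Lp}\\
\|{\cal W}_1(t)f\|_{1}&\le C(n,\kappa,T)\,\|f\|_{h^1_L}.\label{h1}
\end{align}
\end{theorem}

The manifold may be noncompact and arbitrarily collapsed, and $T$ may exceed the conjugate radius. The usual local Hardy space atoms have bounded $h^1_L$ norm (see Section 6), so (\ref{h1}) contains the classical endpoint estimate.

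\begin{corollary}\label{c1}
Let $L=-{\rm div}(A\nabla)$ in $\RR^n$, $n\ge2$, where $A\in W^{2,\infty}(\RR^n)$ is real, symmetric and uniformly elliptic. Then ${\cal W}_p(t)$ is bounded in $L^p(\RR^n)$ for every $1<p<\infty$, locally uniformly in $t$.
\end{corollary}

On the H\"older scale this hypothesis is the weakest possible.

\begin{theorem}\label{t2}
Let $n\ge2$ and $0<\beta<1$. There is a function $a\in C^{1,\beta}(\RR^n)$, $\frac12\le a\le\frac32$, such that $L=-{\rm div}(a\nabla)$ satisfies
\[
\sup_{0\le t\le3}\|(1+L)^{-\sigma/2}\cos(t\sqrt L)\|_{L^p\to L^p}=\infty
\]
whenever $1<p<\infty$ and $0\le\sigma<\big(n-1+\frac{1-\beta}{3+\beta}\big)\big|\frac1p-\frac12\big|$.
\end{theorem}

Our starting point is the idea of S.\,Hofmann and S.\,Mayboroda \cite{HM} for operators without usable kernel bounds. One decomposes $f$ into molecules by means of a square function built from $L$. Cancellation means belonging to the range of a high power of $L$, and size is measured by $L^2$ norms on a sequence of growing sets. Related spaces were introduced independently in \cite{AMR}. The use of compactly supported $\widehat\Psi$ follows \cite{HLMMY}, and local versions appear in \cite{CMM}.

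Here the growing sets are neighborhoods of the wave front. Let $u$ be the wave generated by a molecule of frequency $\la$ and radius $1/\la$. Running the Ricci flow for time $1/(\la K)$ changes $u$ by $O(1/K)$ in $L^2$. For the smoothed metric we convert the powers of $L$ into time derivatives, and deduce from energy estimates that the wave lives on a set of measure at most $CK^{3/2}/\la$. Since $K^{-1}K^{3/4}$ is summable over dyadic $K$, we obtain $\|u\|_1\le C\la^{-1/2}\|u\|_2$. The dimension does not enter this count.

Several ingredients are borrowed. Regularizing the metric at length $\la^{-1/2}$, which is the case $K=1$, is the device of \cite{Sm2}. The angular decomposition is that of \cite{SSS}, and the commutator argument is in the spirit of \cite{Kl}. Our way of summing molecules in $L^p$ is that of \cite{HNS}.

Section 2 collects geometric and spectral preliminaries. Sections 3 and 4 deal with a single wave packet moving along a geodesic. Section 5 contains the estimate for molecules, and Section 6 the proofs of Theorem \ref{t1} and Corollary \ref{c1}. Theorem \ref{t2} is proved in Section 7.

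\section{Notation and preliminaries}

In order to cover Corollary \ref{c1}, we prove Theorem \ref{t1} for the slightly more general operator
\begin{equation}\label{L}
L=-\Delta+q,\qquad q=\Delta\rho/\rho,
\end{equation}
where $\rho>0$ is smooth and $\rho$, $1/\rho$, $q$ are bounded. Constants may depend on these bounds, on $n$, $p$, $T$, $\Phi$, and on the orders of the derivatives and weights involved. They never depend on the parameters $\la,\mu,K,r$ below.

The operator $\rho^{-1}L\rho=-\rho^{-2}{\rm div}(\rho^2\nabla)$ is associated to a Dirichlet form. Hence $L\ge0$ and $e^{-tL}$ is uniformly bounded in $L^p$, $1\le p<\infty$. It follows that $(1+L)^a(\omega^2+L)^{-a}$ is bounded in $L^p$ for all $a\in\RR$, $\omega>0$. We may therefore multiply $g$ by a large constant; this changes $T$ and only lowers the height of the cones in (\ref{S}). From now on $|q|\le1$ and $\kappa$ is a small dimensional constant.

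\begin{lemma}\label{shi} {\rm(\cite{Sh}; see also \cite{BMR})} For $\mu\ge1$, the Ricci flow of $g$ at time $\mu^{-2}$ is a complete metric $g_\mu$ such that
\begin{equation}\label{gmu}
e^{-C\kappa/\mu^{2}}g\le g_\mu\le e^{C\kappa/\mu^{2}}g,\qquad |\nabla^k{\rm Rm}(g_\mu)|\le C_k\kappa\,\mu^k,\quad k\ge0.
\end{equation}
\end{lemma}

We write $L_\mu:=-\Delta_{g_\mu}$. We take $\kappa$ so small that $g$ and all $g_\mu$ have curvature in $[-1,1]$ and, by the Bishop--Gromov theorem, satisfy
\begin{equation}\label{dbl}
|B(x,R)|\le C(R/r)^ne^{R/2}|B(x,r)|,\qquad 0<r\le R.
\end{equation}

\begin{lemma}\label{harm} Let $B(x,\iota)$ be a relatively compact ball in a manifold with curvature in $[-1,1]$, and let ${\rm inj}(x)\ge\iota$. For $\varrho\le c(n,\iota)$ there are harmonic coordinates $z$ on $B(x,\varrho)$ with
\begin{equation}\label{jk}
|g_{ij}-\delta_{ij}|\le C\varrho^2,\qquad|\pa g_{ij}|\le C\varrho.
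\end{equation}
If also $|\nabla^k{\rm Rm}|\le C_k\mu^k$ for all $k$, and $\varrho\ge1/\mu$, then
\begin{equation}\label{jk2}
|\pa^{k}g_{ij}|+|\nabla^{k+1}z|\le C\varrho\,\mu^{k-1},\qquad k\ge1.
\end{equation}
\end{lemma}

\bp The first assertion is the theorem of Jost and Karcher \cite{JK}. We apply it on $B(x,2\varrho)$. In harmonic coordinates $\frac12g^{kl}\pa_k\pa_lg_{ij}+Q_{ij}(g,\pa g)=-{\rm Ric}_{ij}$, with $Q$ quadratic in $\pa g$. Dilate a ball of radius $1/\mu$ to unit size. Then $\pa g$ is $O(\varrho/\mu)$, and all covariant derivatives of ${\rm Ric}$ are $O(\mu^{-2})=O(\varrho/\mu)$. Interior elliptic estimates give $\pa^kg=O(\varrho/\mu)$ for $k\ge1$. Scaling back, and noting that the components of $-\nabla^2z$ are the Christoffel symbols, we get (\ref{jk2}). \ep

We shall use Lemma \ref{harm} only for metrics of bounded curvature on a Euclidean ball or tube which are comparable to the Euclidean metric. Away from the boundary, their injectivity radius is bounded below, by \cite[\S4]{CGT}.

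The first example is the {\it lifted ball} $\widetilde B$ at $x\in M$. This is the unit ball of $T_xM$ with the metric pulled back by $\pi=\exp_x$. For a local isometry $\pi$ and compactly supported $v$ we set $\pi_*v(y):=\sum_{\pi(z)=y}v(z)$. The map $\pi_*$ is a contraction in $L^1$ and commutes with the Laplacian.

Let ${\cal N}(y,r)$ be the number of preimages of $y$ in the ball $\widetilde B(r)\subset\widetilde B$ of radius $r$ about $0$. Lifting a minimal geodesic gives ${\cal N}(y,r)\le{\cal N}(y',r+d(y,y'))$. Integrating in $y$ or $y'$, we obtain for $r<1/2$
\begin{equation}\label{count}
{\cal N}(x,r)\,|B(x,r)|\le Cr^n,\qquad r^n\le C{\cal N}(x,2r)\,|B(x,r)|.
\end{equation}

\begin{lemma}\label{coll} If ${\rm inj}(x)\le r\le1$, then $|B(x,1)|\le Cr^{1-n}|B(x,r)|$.
\end{lemma}

\bp Fix $c=c(n)$ so small that $\widetilde B(4c)$ is strongly convex. By (\ref{dbl}) we may assume $r<c/100$. By Klingenberg's lemma there is $v_0\ne0$ with $\pi(v_0)=x$ and $|v_0|\le2r$. Let $\tau(v)$ be the endpoint of the lift, starting at $v_0$, of the geodesic $\exp_x(tv)$, $0\le t\le1$. Then $\pi\tau=\pi$ and $\tau$ preserves distances in $\widetilde B(2c)$. It has no fixed point, by uniqueness of lifts.

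If the orbit $\tau^j(0)$ stayed in $\widetilde B(c)$, it would be finite, and $\tau$ would fix its center of mass. So the orbit leaves $\widetilde B(c)$, in steps of length at most $2r$. Before doing so it visits at least $c'/r$ points which are $5r$-separated. The ball of radius $2r$ about each of them contains at least ${\cal N}(x,2r)$ preimages of $x$. Thus ${\cal N}(x,2c)\ge c'r^{-1}{\cal N}(x,2r)$, and the lemma follows from (\ref{count}) and (\ref{dbl}). \ep

The next lemma is standard (cf. \cite{CGT}). It holds for $L_\mu$ as well as for $L$.

\begin{lemma}\label{ker} Let $\la\ge1$ and let $F$ be even, with $|F(\xi)|\le(1+|\xi|/\la)^{-2n}$. The kernel $k_F$ of $F(\sqrt L)$ satisfies
\begin{equation}\label{k2}
\|k_F(\cdot,y)\|_2+\la^{-1}\|\nabla_yk_F(\cdot,y)\|_2\le C|B(y,1/\la)|^{-1/2}.
\end{equation}
If also ${\rm supp}\,\widehat F\subset[-R,R]$, $R\ge1/\la$, then $k_F(x,y)=0$ for $d(x,y)>R$, and
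\begin{equation}\label{crude}
\|F(\sqrt L)\|_{L^p\to L^p}\le C(\la R)^{n/2}e^{R/4},\qquad1\le p\le\infty.
\end{equation}
\end{lemma}

\bp Let $v=F(\sqrt L)f$, $\|f\|_2=1$. Then $\|(L/\la^2)^kv\|_2\le1$ for $k\le n$. By (\ref{count}), the lifts of these functions have $L^2$ averages at most $C|B(y,1/\la)|^{-1/2}$ on the lifted ball $\widetilde B(c/\la)$ at $y$. Iterated interior $W^{2,p}$ estimates in harmonic coordinates give the same bound for $|v(y)|+\la^{-1}|\nabla v(y)|$. This is (\ref{k2}). The support property is finite speed of propagation. The Cauchy--Schwarz inequality and (\ref{dbl}) give (\ref{crude}) for $p=1$. The other cases follow by duality and interpolation. \ep

\begin{lemma}\label{stab} If $1\le\mu\le\la$ and $|t|\le T$, then
\[
\big\|\Psi(\sqrt L/\la)\cos(t\sqrt L)-\Psi(\sqrt{L_\mu}/\la)\cos(t\sqrt{L_\mu})\big\|_{L^2\to L^2}\le C\la\mu^{-2}.
\]
\end{lemma}

\bp Conjugating $L_\mu$ by the square root of the ratio of the volume forms, we obtain an operator $L'$ which is self-adjoint on the same space as $L$. This ratio is $1+O(\mu^{-2})$, so we may replace $L_\mu$ by $L'$. Let $\Lambda>0$ and $\eta:=\mu^{-2}+\Lambda^{-2}$. The resolvents $R=(1+L/\Lambda^2)^{-1}$ and $R'=(1+L'/\Lambda^2)^{-1}$ satisfy $\|R-R'\|\le C\eta$. Indeed, the term $\mu^{-2}$ comes from comparing quadratic forms by (\ref{gmu}), and the term $\Lambda^{-2}$ from $q$.

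For bounded self-adjoint operators, $\|e^{i\tau H}-e^{i\tau H'}\|\le|\tau|\,\|H-H'\|$. If $\psi\in C_0^\infty(0,\infty)$, then $\psi(\sqrt L/\Lambda)$ is a $C_0^\infty$ function of $R$. So by Fourier inversion
\[
\|\psi(\sqrt L/\Lambda)-\psi(\sqrt{L'}/\Lambda)\|\le C_\psi\eta.
\]
Choose $\widetilde\psi\in C_0^\infty(0,\infty)$ with $\widetilde\psi(\xi)=\xi$ on ${\rm supp}\,\psi$, and put $H=\Lambda\widetilde\psi(\sqrt L/\Lambda)$. The operator $\psi(\sqrt L/\Lambda)\cos(t\sqrt L)=\psi(\sqrt L/\Lambda)\cos(tH)$ then differs from its analogue for $L'$ by at most $C_\psi(1+\Lambda)\eta$.

Finally, write $\Psi(\xi)=\sum_{j\in\mathbb Z}2^{-3|j|}\psi_j(2^{-j}\xi)$ for $\xi\ge0$, with $\psi_j$ bounded in $C_0^\infty([\frac12,2])$, and sum over $\Lambda=2^j\la$. \ep

\section{Coordinates along a geodesic}

In this section the metric is $g_\mu$, with $\mu$ large. Let $\gamma$ be a unit speed geodesic, with a parallel orthonormal frame $e_1=\dot\gamma,e_2,\dots,e_n$. For $x=(x_1,x')$ in the tube ${\cal T}:=\RR\times\{|x'|<c_0\}$ set
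\[
\pi_\gamma(x):=\exp_{\gamma(x_1)}\Big(\sum_{j\ge2}x_je_j(x_1)\Big).
\]
By the Jacobi equation, the coefficients of $\pi_\gamma^*g_\mu$ are $\delta_{ij}+O(|x'|^2)$. We fix $c_0$ small and give ${\cal T}$ this metric, so that $\pi_\gamma$ is a local isometry. The Fermi coordinates $x$ are too rough for our purposes, and we regularize them at the scale of the distance to the axis.

\begin{lemma}\label{coord} Let $\varrho:=|x'|+1/\mu$. There are $c_1=c_1(n)>0$ and coordinates $y$ on a part of ${\cal T}$, with range $\RR\times\{|y'|<c_1\}$, such that
\begin{equation}\label{y}
|y-x|\le C\varrho^3,\qquad|\nabla^ky|\le C\varrho\,\mu^{k-2},\quad k\ge2.
\end{equation}
In these coordinates the Laplacian is $(\delta^{ij}+a^{ij})\pa_i\pa_j+b^j\pa_j$, where
\begin{equation}\label{ab}
|a|\le C(|y'|+1/\mu)^2,\qquad|\pa^{k+1}a|+|\pa^kb|\le C(|y'|+1/\mu)\,\mu^{k},\quad k\ge0.
\end{equation}
\end{lemma}

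\bp Cover $\{|x'|\le2c_1\}$ by balls $B(x^{(i)},\varrho_i/20)$, $\varrho_i:=\varrho(x^{(i)})$, such that the balls $B_i:=B(x^{(i)},\varrho_i/2)$ have bounded overlap. Note that $\varrho\approx\varrho_i$ on $B_i$. Let $z_i$ be the chart of Lemma \ref{harm} on $B(x^{(i)},\varrho_i)$.

By F.\,John's theorem \cite{Jo}, a $C^1$ map on a ball of radius $\varrho$ whose differential is everywhere $\eps$-close to $O(n)$ is $C\eps\varrho$-close to a Euclidean isometry. This applies to $x\circ z_i^{-1}$ with $\eps=C\varrho_i^2$. After composing $z_i$ with an isometry, we thus have $|z_i-x|\le C\varrho^3$ on $B_i$.

Let $\{\chi_i\}$ be a partition of unity subordinate to the balls $B(x^{(i)},\varrho_i/10)$, made from bump functions of $z_i/\varrho_i$. By (\ref{jk2}),
\[
|\nabla\chi_i|\le C\varrho^{-1},\qquad|\nabla^k\chi_i|\le C\varrho^{-2}\mu^{k-2},\quad k\ge2.
\]
On ${\rm supp}\,\chi_i\cap{\rm supp}\,\chi_j$ we have
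\[
|z_i-z_j|\le C\varrho^3,\qquad|\nabla(z_i-z_j)|\le C\varrho^2,\qquad|\nabla^k(z_i-z_j)|\le C\varrho\,\mu^{k-2},\quad k\ge2.
\]
The second bound follows by interpolation between the other two, which hold on a ball of radius $c\varrho$ about the point.

Define $y:=\sum_i\chi_iz_i$. Writing $y=z_j+\sum_i\chi_i(z_i-z_j)$, we get (\ref{y}) and $|\nabla(y-z_j)|\le C\varrho^2$. Two points with the same image are at distance $O(\varrho^3)$, so they lie in a ball on which $y$ is $C^1$-close to a chart. Hence $y$ is injective if $c_1$ is small. Its range contains $\{|y'|<c_1\}$ by (\ref{y}) and Brouwer's theorem. Finally, $\delta^{ij}+a^{ij}=\langle\nabla y_i,\nabla y_j\rangle$ and $b^j=\Delta y_j$, and the Christoffel symbols are the components of $-\nabla^2y$. This gives (\ref{ab}). \ep

\section{Propagation of wave packets}

Multiply $a$ and $b$ by a cutoff in $y'$ which equals $1$ for $|y'|\le c_1/2$ and is supported in $|y'|<c_1$. This preserves (\ref{ab}), and we may assume $|a|\le\frac12$. We study
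\[
\Box:=\pa_t^2-(\delta^{ij}+a^{ij})\pa_i\pa_j-b^j\pa_j\qquad\mbox{in }\RR^{1+n}.
\]
Here $\pa$ denotes the gradient in $(t,y)$, and $\pa'$ the gradient in $y'$. Let $\la^{1/2}\le\mu\le\la$ and $\theta:=\mu/\la$. Then
\begin{equation}\label{par}
1/\mu\le\theta\le1,\qquad1/\la\le\theta^2.
\end{equation}
We use the weights
\[
w(y):=1+|y'|/\theta,\qquad w_t(y):=w(y)+\big||y_1|-|t|\big|/\theta^2.
\]
A function $f\in C_0^\infty(B(0,1))$ is called a {\it packet} if
\begin{equation}\label{pack}
\|w_0^m(\pa_1/\la)^l(\pa'/\mu)^\beta f\|_2\le C_{m,l,\beta}\qquad\mbox{for all }m,l,\beta.
\end{equation}

\begin{proposition}\label{prop} Let $\Box u=0$, $u(0)=f$, $\pa_tu(0)=0$, where $f$ is a packet, and set $u_N:=(\pa_t/\la)^Nu$. For each $m$ there is $N(m,n)$ such that for every $N\ge N(m,n)$
\[
\sup_{|t|\le T}\big\|w_t^m\big(|u_N(t)|+\la^{-1}|\pa u_N(t)|\big)\big\|_2\le C.
\]
\end{proposition}

\bp {\bf Step I}. We first treat the transversal variables. Let ${\cal Z}_d$ be the set of operators
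\[
Z=(y'/\theta)^\nu(\pa/\la)^\alpha(\pa'/\mu)^\beta,\qquad|\nu|\le|\alpha|,\quad|\alpha|+|\beta|\le d.
\]
We claim that for smooth $v$ with compact support in $y$
\begin{equation}\label{en}
\sup_{|t|\le T}\sum_{Z\in{\cal Z}_d}\|Z\pa v(t)\|_2\le C\sum_{Z\in{\cal Z}_d}\Big(\|Z\pa v(0)\|_2+\sup_{|t|\le T}\|Z\Box v(t)\|_2\Big).
\end{equation}
The commutator $[\pa,Z]$ has the form $C\mu^{-1}Z'\pa$ with $Z'\in{\cal Z}_{d-1}$, so $\sum|Z\pa v|\approx\sum|\pa Zv|$. Since $\pa a$ and $b$ are bounded, the usual energy inequality holds for $\Box$. By Gronwall's lemma it suffices to show that
\begin{equation}\label{comm}
|[\Box,Z]v|\le C\sum_{Z'\in{\cal Z}_d}|Z'\pa v|.
\end{equation}

Consider the terms in which $\Box$ differentiates $(y'/\theta)^\nu$. They occur only if $|\alpha|\ge1$. The flat Laplacian produces $\theta^{-1}\pa'=\la\,\pa'/\mu$, with one power of $y'/\theta$ removed. The factor $\la$ turns one $\pa/\la$ into $\pa$, and the result is of the required form. The coefficient $a$ produces $\theta^{-1}a\,\pa$, and $\theta^{-1}|a|\le Cw$ at most restores the removed power. The remaining terms have at least one power removed and a coefficient $O(\theta^{-2})=O(\la)$, which is used in the same way.

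Now suppose that $i$ of the factors $\pa/\la$ and $j$ of the factors $\pa'/\mu$ fall on a coefficient, $i+j\ge1$. By (\ref{ab}) and (\ref{par}) the differentiated coefficient is $O(\theta^iw/\la)$ in the case of $a$, and $O(\theta^i)$ in the case of $b$. On its support $\theta w\le C$. So the term coming from $a\,\pa^2v$ is at most
\[
Cw^{|\alpha|-i+1}\big|(\pa/\la)^{|\alpha|-i+1}(\pa'/\mu)^{|\beta|-j}\pa v\big|.
\]
The term coming from $b\,\pa v$ obeys the same bound with $|\alpha|-i$ in place of $|\alpha|-i+1$. This proves (\ref{comm}).

\vskip0.05in\noindent{\bf Step II}. We now treat the longitudinal variable. Put
\[
X:=t-y_1,\qquad D:=(\pa_t-\pa_1)/\mu.
\]
Let ${\cal C}$ be the class of functions $c(y)$ such that, for some $m$, $|\pa^lc|\le C_l\,\mu^lw^m$ for all $l$. By (\ref{ab}) and (\ref{par}),
\begin{equation}\label{C}
a\in\theta^2{\cal C},\qquad b\in\theta\,{\cal C},\qquad D^la\in\la^{-1}{\cal C}\quad(l\ge1).
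\end{equation}
Let ${\cal X}_{j,k}$ consist of the finite sums of expressions
\[
c\,X^jD^k(\pa/\la)^\alpha(\pa'/\mu)^\beta u_N,\qquad c\in{\cal C}.
\]
A negative $k$ is read as $0$, and ${\cal X}_{j,k}=\{0\}$ if $j<0$. Since $\theta D=(\pa_t-\pa_1)/\la$ and $1/\la\le\theta^2$,
\begin{equation}\label{rules}
\theta{\cal X}_{j,k}\subset{\cal X}_{j,k-1},\qquad\frac{\pa'}\mu{\cal X}_{j,k}\subset{\cal X}_{j,k},\qquad\frac\pa\la{\cal X}_{j,k}\subset{\cal X}_{j,k}+{\cal X}_{j-1,k-2}.
\end{equation}
Call $(j,k)$ admissible if $0\le k\le2j$. We claim that for admissible $(j,k)$ each expression in ${\cal X}_{j,k}$ is bounded in $L^2$ for $|t|\le T$, provided $N$ is large enough in terms of its indices.

At $t=0$ this holds for every $N$. Indeed, there $|X|^j\theta^{-k}\le w_0^j$. Moreover $\pa_t^2/\la^2$ can be replaced by $\la^{-2}[(\delta^{ij}+a^{ij})\pa_i\pa_j+b^j\pa_j]$, which maps packets to packets.

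For general $t$ we use induction in the lexicographic order. Let ${\cal Y}$ be the sum of the classes with admissible indices preceding $(j,k)$. By (\ref{rules}), ${\cal Y}$ is preserved by every $Z\in{\cal Z}_d$. We show that
\begin{equation}\label{ind}
\Box v\in\la{\cal Y},\qquad v:=X^jD^ku_N.
\end{equation}
We have
\[
\Box v=X^j[\Box,D^k]u_N+jX^{j-1}\big(2(\pa_t+\pa_1)+2a^{1i}\pa_i+b^1\big)D^ku_N-j(j-1)X^{j-2}a^{11}D^ku_N.
\]
By (\ref{C}), the first term lies in $\la\sum_{l<k}{\cal X}_{j,l}$. The terms with $a^{1i}$ and $b^1$ lie in $\la\theta^2{\cal X}_{j-1,k}\subset\la{\cal X}_{j-1,k-2}$. The last term lies in $\la\theta^4{\cal X}_{j-2,k}\subset\la{\cal X}_{j-2,k-4}$. The term with $\pa_t+\pa_1$ lies in $\la{\cal X}_{j-1,0}$ if $k=0$. If $k\ge1$, the equation gives
\[
X^{j-1}(\pa_t+\pa_1)D^ku_N=\mu^{-1}X^{j-1}D^{k-1}(\Delta_{y'}+a\,\pa^2+b\,\pa)u_N\in\la\theta\sum_{l<k}{\cal X}_{j-1,l}\subset\la{\cal Y}.
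\]
This proves (\ref{ind}).

By (\ref{en}) and the induction hypothesis, $Z\pa_tv/\la$ is bounded in $L^2$ for large $N$. Take $Z=(y'/\theta)^\nu(\pa_t/\la)^{|\nu|}(\pa/\la)^\alpha(\pa'/\mu)^\beta$, with arbitrary $\nu,\alpha,\beta$. Modulo ${\cal Y}$,
\[
Z\pa_tv/\la=(y'/\theta)^\nu X^jD^k(\pa/\la)^\alpha(\pa'/\mu)^\beta u_{N+|\nu|+1},
\]
and the induction is complete.

\vskip0.05in\noindent{\bf Step III}. Take $k=2j$ in Step II, and also apply it with $y_1$ replaced by $-y_1$. We find that
\[
w^m\Big(\frac{t\mp y_1}{\theta^2}\Big)^j\Big(\frac{\pa_t\mp\pa_1}\la\Big)^{2j}(\pa/\la)^\alpha u_N
\]
is bounded in $L^2$ for large $N$. In the expansion of $(2\pa_t)^{4j}=[(\pa_t-\pa_1)+(\pa_t+\pa_1)]^{4j}$, every term contains one of the two factors at least $2j$ times. Since $\min_\pm|t\mp y_1|=||y_1|-|t||$, the proposition follows. \ep

\section{Estimates for molecules near the wave front}

Let $\la\ge1$, $1/\la\le r\le1$, and let $h\in L^2(M)$ be supported in $B=B(x_0,r)$. Our molecules are the functions
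\[
\Psi(\sqrt L/\la)h=(L/\la^2)^{N_0}\Phi(\sqrt L/\la)^2h.
\]

\begin{theorem}\label{mol} For $|t|\le T$, the function $U:=\cos(t\sqrt L)\Psi(\sqrt L/\la)h$ satisfies
\begin{equation}\label{L1}
\|U\|_1\le C(\la r)^{1/4}\,r^{-(n-1)/2}\,|B|^{1/2}\|h\|_2.
\end{equation}
\end{theorem}

The following statement plays the part of an off-diagonal estimate.

\begin{proposition}\label{off} Suppose that $\la$ is large, $\|h\|_2=1$, ${\rm inj}(x_0)>r$ and $\la r\le K\le\la^{2/3}$. Then there are a function $U_K$ and a set $E_K\subset M$ such that
\[
\|U-U_K\|_2\le CK^{-1},\qquad|E_K|\le CK^{3/2}\la^{-1},\qquad\|U_K\|_{L^1(M\setminus E_K)}\le CK^{-1}\la^{-1/2}.
\]
\end{proposition}

\bp Set $\mu:=(\la K)^{1/2}$ and $\theta:=\mu/\la$. Then
\[
r\le\theta^2=K/\la,\qquad\theta\le\la^{-1/6}\le K^{-1/4}.
\]
By Lemma \ref{stab}, replacing $L$ by $L_\mu$ changes $U$ by at most $C/K$ in $L^2$. We make this replacement and work with the metric $g_\mu$.

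\vskip0.05in\noindent{\bf Step I}. We decompose the data. On the lifted ball $\widetilde B$ at $x_0$, take coordinates $z$ from Lemma \ref{harm}, of a fixed radius, normalized by $z(0)=0$ and $g_{ij}(0)=\delta_{ij}$.

Lifting $h$ along minimal geodesics gives $h_0$, supported in $\widetilde B(2r)$, with $\pi_*h_0=h$ and $\|h_0\|_2\le C$. Let $\widetilde L$ be the Dirichlet Laplacian of $\widetilde B$, and let $\widetilde h:=\Phi(\widetilde L^{1/2}/\la)h_0$. By finite speed of propagation, $\widetilde h$ is supported in $|z|\le Cr$, and $\pi_*\widetilde h=\Phi(\sqrt{L_\mu}/\la)h$. Hence
\[
U={\cal U}\widetilde h,\qquad\mbox{where}\quad{\cal U}f:=\Phi(\sqrt{L_\mu}/\la)\cos(t\sqrt{L_\mu})\,\pi_*(\widetilde L/\la^2)^{N_0}f.
\]
Elliptic estimates at length $1/\la\le1/\mu$ give $\|\pa^k\widetilde h\|_2\le C\la^k$. So the Fourier transform of $\widetilde h$ in $z$ obeys
\begin{equation}\label{hat}
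|\pa_\xi^k({\cal F}\widetilde h)(\xi)|\le C_{k,l}\,r^{k+n/2}(1+|\xi|/\la)^{-l}.
\end{equation}

Let $\omega$ run over a maximal $\theta$-separated subset of the unit sphere; it has $O(\theta^{1-n})$ elements. As in \cite{SSS} (see \cite[IX.4]{St}), there is a partition of unity $\{\eta_\omega\}$, homogeneous of degree $0$, with $\eta_\omega$ supported where $|\xi/|\xi|-\omega|\le2\theta$ and
\[
|(\omega\cdot\pa_\xi)^l\pa_\xi^k\eta_\omega|\le C|\xi|^{-l}(\theta|\xi|)^{-k}.
\]
Let $\varphi\in C_0^\infty(\RR^n)$ equal $1$ on the unit ball. Let $\chi$ be a fixed cutoff with small support, equal to $1$ near $z=0$. With $D_z=-i\pa_z$, write $\widetilde h=f_*+\sum_\omega f_\omega$, where
\[
f_*:=\chi\,\varphi(\theta^2D_z)\widetilde h,\qquad f_\omega:=\chi\,\eta_\omega(D_z)(1-\varphi(\theta^2D_z))\widetilde h.
\]
We define $U_K:=\sum_\omega{\cal U}f_\omega$.

\vskip0.05in\noindent{\bf Step II}. We estimate $U-U_K={\cal U}f_*$. By (\ref{hat}), $|\pa^kf_*|\le Cr^{n/2}\theta^{-2n-2k}(1+|z|/\theta^2)^{-3n}$. Each derivative of the coefficients of $\widetilde L$ costs at most a factor $\mu$, and $(\theta^{-2}+\mu)/\la\le2K^{-1/4}$. Therefore
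\[
|(\widetilde L/\la^2)^{N_0}f_*|\le CK^{-N_0/2}r^{n/2}\theta^{-2n}(1+|z|/\theta^2)^{-3n}.
\]
Since ${\rm inj}(x_0)>1/\la$, (\ref{dbl}) gives $|B(\pi z,1/\la)|\ge c\la^{-n}(1+\la|z|)^{-n}$. By (\ref{k2}) and Minkowski's inequality,
\[
\|{\cal U}f_*\|_2\le CK^{-N_0/2}(\la r)^{n/2}K^{n/2}\le CK^{-1},
\]
provided $N_0\ge2n+2$.

\vskip0.05in\noindent{\bf Step III}. We show that $f_\omega$ is a multiple of a packet. Rotate the coordinates $z$ so that $\omega=(1,0,\dots,0)$. The multiplier defining $f_\omega$ is supported where $|\xi|\ge\theta^{-2}$ and $|\xi'|\le C\theta|\xi|$, and it remains bounded under $\theta^{-2}\pa_{\xi_1}$ and $\theta^{-1}\pa_{\xi'}$. By (\ref{hat}), the inequality $r\le\theta^2$ and Plancherel's theorem, $f_\omega/\Gamma$ satisfies (\ref{pack}) in the variable $z$, where
\[
\Gamma:=K^{n/2}\theta^{(n-1)/2}\ge r^{n/2}(\la^n\theta^{n-1})^{1/2}.
\]

Let $\gamma$ be the geodesic through $x_0$ with initial frame $e_j=\pa/\pa z_j$. A fixed neighborhood of $0$ in its tube ${\cal T}$ is isometric to one in $\widetilde B$, compatibly with the projections to $M$. So we may regard $f_\omega$ as a function on ${\cal T}$, supported in $|y|<c_1/4$.

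The Christoffel symbols in the coordinates $z$ are bounded, so that $x=z+O(|z|^2)$. By (\ref{y}), (\ref{jk2}) and interpolation,
\[
|y-z|\le C(|z|+\theta)^2,\qquad|\pa_zy-I|\le C(|z|+\theta),\qquad|\pa_z^ky|\le C\mu^{k-2},\quad k\ge2.
\]
Thus $w_0(y)\le Cw_0(z)^2$, and $\pa_{y'}/\mu=\pa_{z'}/\mu+c(z)\pa_z/\la$ with $|\pa^kc|\le C\mu^kw_0(z)$. It follows that $f_\omega/\Gamma$ is a packet in the variable $y$ as well.

\vskip0.05in\noindent{\bf Step IV}. We propagate the packet and return to $M$. Let $u$ solve $\Box u=0$ with data $(f_\omega,0)$. Fix a large $m=m(n)$, and let $N_0$ be even with $2N_0\ge N(m,n)$. Let $\zeta(y')$ equal $1$ for $|y'|\le c_1/4$ and be supported in $|y'|<c_1/2$. Put $v:=\zeta u_{2N_0}$.

The support of $v(t)$ is bounded uniformly for $|t|\le T$, and $w_t\ge c/\theta$ on the support of $\Box v=[\Box,\zeta]u_{2N_0}$. Also $|\{w_t\le R\}|\le CR^n\theta^{n+1}$. Proposition \ref{prop} and the Cauchy--Schwarz inequality give, for $R\ge1$,
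\begin{equation}\label{tail}
\|\Box v(t)\|_1\le C\Gamma\la\theta^m,\qquad\|v(t)\|_{L^1(w_t>R)}\le C\Gamma\theta^{(n+1)/2}R^{n/2-m}.
\end{equation}
On the support of $v$, $\Box$ is the wave operator of ${\cal T}$. The Cauchy data of $v$ are $((\widetilde L/\la^2)^{N_0}f_\omega,0)$. Duhamel's formula on $M$ yields
\[
{\cal U}f_\omega=\Phi(\sqrt{L_\mu}/\la)\Big(\pi_{\gamma*}v(t)-\int_0^t\frac{\sin((t-\tau)\sqrt{L_\mu})}{\sqrt{L_\mu}}\,\pi_{\gamma*}\Box v(\tau)\,d\tau\Big).
\]
By (\ref{crude}), the integral contributes at most $C\Gamma\la^{1+n/2}\theta^m$ in $L^1$. By the same lemma, $\Phi(\sqrt{L_\mu}/\la)$ is uniformly bounded in $L^1$, and it enlarges supports by at most $1/\la\le\theta^2$.

Take $R:=K^{1/(4n)}$. Since $R\theta\le\la^{-1/12}$, the set $\{w_t\le CR\}$ lies well inside the tube. By lifting paths, $\pi_\gamma(\{w_t\le CR\})$ contains the $1/\la$-neighborhood of $\pi_\gamma(\{w_t\le R\})$. Let $E_K$ be the union over $\omega$ of the sets $\pi_\gamma(\{w_t\le CR\})$. Then $|E_K|\le CR^n\theta^2\le CK^{3/2}/\la$, and by (\ref{tail})
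\[
\|U_K\|_{L^1(M\setminus E_K)}\le CK^{(n+1)/2}\la^{-1/2}R^{n/2-m}+C\Gamma\la^{1+n/2}\theta^{m+1-n}.
\]
For $m=m(n)$ large this is at most $CK^{-1}\la^{-1/2}$. \ep

\noindent{\it Proof of Theorem \ref{mol}}.\,\, Let $\|h\|_2=1$. The function $U$ is supported in $B^*:=B(x_0,T+2)$, so $\|U\|_1\le C|B(x_0,1)|^{1/2}$. By (\ref{dbl}) this implies (\ref{L1}) when $\la$ is bounded. It does so too when $r\ge\la^{-1/3}$, since then $r^{-1/2}\le(\la r)^{1/4}$. By Lemma \ref{coll} it implies (\ref{L1}) when ${\rm inj}(x_0)\le r$.

In the remaining case $|B|\ge cr^n$, and Proposition \ref{off} applies to $K_i:=2^i\la r$, $0\le i\le I$, where $K_I\approx\la^{2/3}$. We use the Cauchy--Schwarz inequality on $E_{K_0}$, on $E_{K_i}\cup E_{K_{i+1}}$, and on $B^*$, whose volume is at most $C$:
\begin{align*}
\|U\|_1&\le\|U_{K_0}\|_1+\sum_{i<I}\|U_{K_{i+1}}-U_{K_i}\|_1+\|U-U_{K_I}\|_{L^1(B^*)}\\
&\le C\la^{-1/2}\Big(K_0^{3/4}+\sum_iK_i^{-1/4}\Big)+C\la^{-2/3}\le C(\la r)^{1/4}r^{1/2}.
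\end{align*}
This is (\ref{L1}). \ep

\section{Molecular decomposition and proof of the main theorem}

\begin{lemma}\label{sq} For $1<p\le2$ we have $\|Sf\|_p\le C\|f\|_p$.
\end{lemma}

\bp The case $p=2$ follows from Fubini's theorem, (\ref{dbl}) and the spectral theorem. Let $a$ have mean zero and be supported in $B(y,r)$, $r\le1$. By (\ref{k2}), for $r\le s\le1$,
\[
\|\Psi(s\sqrt L)a\|_2\le C(r/s)\,|B(y,s)|^{-1/2}\|a\|_1.
\]
If $d:=d(x,y)\ge3r$, only $s\ge d/3$ contributes to $Sa(x)$. Hence $Sa(x)\le C\|a\|_1\,r/(d\,|B(y,d)|)$, and $Sa(x)=0$ for $d>3$. So the integral of $Sa$ outside $B(y,3r)$ is at most $C\|a\|_1$.

The weak $(1,1)$ bound now follows from the Calder\'on--Zygmund decomposition at scales at most $1$. A selected cube $Q$ of unit size needs no cancellation, because $S(f1_Q)$ is supported in a set of measure at most $C|Q|$. Interpolation completes the proof. \ep

The same estimates show that local Hardy space atoms are bounded in $h^1_L$. By Lemma \ref{sq} and duality, Theorem \ref{t1} is a consequence of the next result.

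\begin{theorem} If $1\le p<2$, $|t|\le T$ and $f\in L^2(M)$, then
\[
\|{\cal W}_p(t)f\|_p\le C(\|f\|_p+\|Sf\|_p).
\]
\end{theorem}

\bp {\bf Step I}. Write ${\cal W}_p(t)=m(\sqrt L)$ and $\sigma=\sigma_p$. We use the reproducing formula
\[
1=\Phi_0(\xi)+\int_0^1\Psi(s\xi)^3\,\frac{ds}s,
\]
which defines an even entire function $\Phi_0$, rapidly decreasing in horizontal strips. The function $m$ is holomorphic for $|{\rm Im}\,\xi|<1$. So the Fourier transform of $m\Phi_0$ and all its derivatives are $O(e^{-|\tau|/2})$. We cut it into even pieces supported in $j-1\le|\tau|\le j+1$ and apply (\ref{crude}) with $\la=1$. This shows that $(m\Phi_0)(\sqrt L)$ is bounded in $L^p$.

Next, $m(\xi)\Psi(s\xi)=\sum_\pm m_\pm(\xi)e^{\pm it\xi}$. As $N_0$ is large, $|m_\pm^{(l)}(\xi)|\le Cs^{\sigma+l}(1+s|\xi|)^{-2}$ for $|{\rm Im}\,\xi|\le\frac12$ and $l\le n+2$. Hence
\[
m(\xi)\Psi(s\xi)=s^\sigma\int_\RR k_s(\tau)\cos(\tau\xi)\,d\tau,\qquad|k_s(\tau)|\le\frac Cs\,e^{-|\tau|/2}\sum_\pm\Big(1+\frac{|\tau\pm t|}s\Big)^{-n-2}.
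\]
For $|\tau|>T+1$ we have $|k_s(\tau)|\le Cs^{n+1}e^{-|\tau|/2}$. By (\ref{crude}), the $L^p$ norm of the operator $\Psi(s\sqrt L)^2\cos(\tau\sqrt L)$ is then at most $C(|\tau|/s)^{n/2}e^{|\tau|/4}$. So these $\tau$ contribute at most $C\|f\|_p$. It remains to estimate
\begin{equation}\label{main}
\int_0^1s^\sigma G_s\Psi(s\sqrt L)f\,\frac{ds}s,\qquad G_s:=\int_{|\tau|\le T+1}k_s(\tau)\cos(\tau\sqrt L)\Psi(s\sqrt L)\,d\tau.
\end{equation}
Since $\|k_s\|_1\le C$, the operator $G_s$ satisfies the bound (\ref{L1}) with $\la=1/s$, and its multiplier is at most $C\Psi(s\xi)$ in absolute value.

\vskip0.05in\noindent{\bf Step II}. Take nested partitions ${\cal D}_j$, $j\ge0$, of $M$ into dyadic cubes, constructed as in \cite{Ch}. Each cube of ${\cal D}_j$ has diameter at most $2^{-j-1}$ and contains a ball of radius $c2^{-j}$. Cubes of different generations are regarded as different. Fix $s\in(\frac12,1]$ and set
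\[
F_j:=\Psi(2^{-j}s\sqrt L)f,\qquad S_s:=\Big(\sum_{j\ge0}\sum_{I\in{\cal D}_j}\frac{1_I}{|I|}\int_I|F_j|^2\Big)^{1/2}.
\]
Then $\int_{1/2}^1S_s^2\,ds\le C(Sf)^2$. Since $p\le2$, it follows that $\int_{1/2}^1\|S_s\|_p\,ds\le C\|Sf\|_p$. To bound (\ref{main}) it is therefore enough to prove
\begin{equation}\label{goal}
\Big\|\sum_{j\ge0}2^{-j\sigma}G_{2^{-j}s}F_j\Big\|_p\le C\|S_s\|_p.
\end{equation}

Let $O_k:=\{S_s>2^k\}$. If $I\in{\cal D}_j$ and $F_j1_I\neq0$, there is a unique $k=k(I)$ with
\[
|I\cap O_k|>|I|/2\ge|I\cap O_{k+1}|.
\]
Let $Q(I)$ be the ancestor $Q$ of $I$ of least generation such that $|Q\cap O_{k(I)}|>|Q|/2$. For fixed $k$ these cubes are disjoint, and their total measure is at most $2|O_k|$. For fixed $k$ and $Q$,
\[
\sum_j\ \sum_{I\in{\cal D}_j:\ k(I)=k,\ Q(I)=Q}\ \int_I|F_j|^2\le2\int_{Q\setminus O_{k+1}}S_s^2\le C4^k|Q|.
\]
For $Q\in{\cal D}_i$ and $l\ge0$, let $h_{Q,l}$ be the restriction of $F_{i+l}$ to the union of the cubes $I\in{\cal D}_{i+l}$ with $Q(I)=Q$. Since $p/2\le1$, for each $l$
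\begin{equation}\label{coef}
\sum_Q|Q|^{1-p/2}\|h_{Q,l}\|_2^p\le C\sum_k2^{kp}|O_k|\le C\|S_s\|_p^p.
\end{equation}

\vskip0.05in\noindent{\bf Step III}. For an arbitrary sequence ${\bf h}=(h_Q)$, $h_Q\in L^2(Q)$, define
\[
{\cal G}_l{\bf h}:=\sum_{i\ge0}\sum_{Q\in{\cal D}_i}G_{2^{-i-l}s}h_Q.
\]
By the spectral theorem, $\|{\cal G}_l{\bf h}\|_2^2\le C\sum_Q\|h_Q\|_2^2$. By Theorem \ref{mol},
\[
\|{\cal G}_l{\bf h}\|_1\le C\sum_Qd_Q\|h_Q\|_2,\qquad d_Q:=2^{l/4}2^{i(n-1)/2}|Q|^{1/2}\quad(Q\in{\cal D}_i).
\]
Complex interpolation of weighted sequence spaces gives $\|{\cal G}_l{\bf h}\|_p^p\le C\sum_Qd_Q^{2-p}\|h_Q\|_2^p$.

Now take $h_Q=2^{-(i+l)\sigma}h_{Q,l}$. Since $p\sigma=(2-p)(n-1)/2$, we obtain from (\ref{coef})
\[
\|{\cal G}_l{\bf h}\|_p^p\le C\,2^{-l(2-p)(\frac{n-1}2-\frac14)}\|S_s\|_p^p.
\]
The function in (\ref{goal}) is the sum of these terms over $l\ge0$, with convergence in $L^2$. As $n\ge2$ and $p<2$, the bounds are summable. \ep

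\noindent{\it Proof of Corollary \ref{c1}}.\,\, Suppose first that $A$ is smooth. The metric $g=A^{-1}$ is complete, and its curvature is bounded in terms of ellipticity and $\|A\|_{W^{2,\infty}}$. With $\rho=(\det A)^{1/4}$ we have $-{\rm div}(A\nabla)=\rho^{-1}(-\Delta_g+q)\rho$, with $q$ as in (\ref{L}). So (\ref{Lp}) holds, with a constant controlled by the same quantities. In general we mollify $A$. The resolvents converge in $L^2$, hence the operators ${\cal W}_p(t)$ converge strongly in $L^2$, and Fatou's lemma applies. \ep

\section{Failure for $C^{1,\beta}$ coefficients}

We prove Theorem \ref{t2} by sending a spherical pulse through a weak diffraction grating. A fixed part of the energy is thereby spread over a shell $K$ times thicker than the pulse. The length scales are those of the counterexamples to Strichartz estimates in \cite{ST}. By duality we may assume $p<2$. Put $\delta:=\frac1p-\frac12$.

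\vskip0.05in\noindent{\bf Step I}. Let $\la\to\infty$, and set
\[
\mu:=\la^{2/(3+\beta)},\qquad K:=\mu^2/\la=\la^{(1-\beta)/(3+\beta)}.
\]
Then $K\le\mu$ and $\mu K=o(\la)$. Write $x=r\omega$ in polar coordinates. On a small spherical cap fix a bump function $\chi\ge0$ and a smooth real function $\phi$ with $|\nabla_\omega\phi|=1$. Fix also a bump function $\zeta\ge0$ on $[-1,1]$. For a small constant $\eps>0$ define
\[
V:=\frac K\la\,\zeta\Big(\frac{K(r-1)}\eps\Big)\chi(\omega)\cos(\mu\phi(\omega)),\qquad L:=-{\rm div}((1+V)\nabla).
\]
Since $|\pa^kV|\le C_\eps\mu^{k-1-\beta}$, the functions $V$ are bounded in $C^{1,\beta}$. Below, the terms $o(\cdot)$ may depend on $\eps$, while the constants $C$ in Steps I and II do not.

Let $f(x)=\la^{n/2}f_0(\la x)$, where $f_0\in C_0^\infty$ is real, radial and nonzero. Let $u_0=\cos(t\sqrt{-\Delta})f$. By the asymptotics of free waves \cite[\S6.2]{Ho}, for $r\approx1$ and $0\le t\le3$,
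\begin{equation}\label{rad}
\Delta u_0=\la^{5/2}r^{-(n-1)/2}F_{\la r}(\la(r-t)),\qquad|F_R(\tau)|\le C(1+|\tau|)^{-5/2}.
\end{equation}
As $R\to\infty$, $F_R$ converges pointwise to a real function $F\not\equiv0$, the second derivative of the radiation field.

The difference $v:=\cos(t\sqrt L)f-u_0$ vanishes for $0\le t\le\frac12$, and it solves
\[
(\pa_t^2+L)v=V\Delta u_0+\nabla V\cdot\nabla u_0.
\]
The last term is $O_\eps(\mu K)=o(\la)$ in $L^2$. By (\ref{rad}) the pulse crosses ${\rm supp}\,V$ in time $O(\eps/K)$, so that $\int_0^3\|V\Delta u_0\|_2\,dt\le C\eps\la+o(\la)$. Hence
\begin{equation}\label{v}
\|\pa v(t)\|_2\le C\eps\la+o(\la),\qquad0\le t\le3.
\end{equation}

\vskip0.05in\noindent{\bf Step II}. Choose $h\in C_0^\infty(0,\infty)$ so that $H(\tau):=\int h(\xi)e^{i\tau\xi}d\xi$ satisfies $\int F\overline{H'}\ne0$. For $\frac12\le t\le3$ set
\[
w:=\la^{1/2}r^{-(n-1)/2}\chi(\omega)e^{i\mu\phi(\omega)}\int h(\xi)e^{i\Theta}d\xi,\qquad\Theta:=\la\xi(r-t)+\frac K{2\xi}\Big(\frac1r-1\Big),
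\]
multiplied by a cutoff in $C_0^\infty(0<r<\infty)$ which equals $1$ on $[\frac14,4]$. Where the cutoff varies, the integral decays rapidly in $\la$.

We have $\Theta_r^2+\mu^2/r^2-\Theta_t^2=O(K^2)$. The $L^2$ bound for nondegenerate oscillatory integrals \cite[IX.1]{St} therefore gives
\[
\|\pa^kw\|_2\le C\la^k,\qquad\|(\pa_t^2-\Delta)w\|_2\le C(\mu+K^2)=o(\la).
\]
On ${\rm supp}\,V$ the second term of $\Theta$ is $O(\eps)$. There $|\pa^kw|\le C\la^{k+1/2}(1+\la|r-t|)^{-3}$, and
\[
\pa_tw=-\la^{3/2}r^{-(n-1)/2}\chi e^{i\mu\phi}\big(H'(\la(r-t))+O(\eps)\big).
\]
As in Step I, it follows that $\int_{1/2}^3\|(\pa_t^2+L)w\|_2\,dt\le C\eps\la+o(\la)$.

Consider $P(t):=\int\big(\pa_tv\,\overline{\pa_tw}+(1+V)\nabla v\cdot\overline{\nabla w}\big)dx$. Then $P(\frac12)=0$ and
\[
P'(t)=\int\Big((\pa_t^2+L)v\ \overline{\pa_tw}+\pa_tv\ \overline{(\pa_t^2+L)w}\Big)dx.
\]
Using (\ref{v}) and then (\ref{rad}), we find for $2\le t\le3$
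\[
P(t)=\int_{1/2}^t\!\int V\Delta u_0\,\overline{\pa_tw}\,dx\,d\tau+O(\eps^2\la^2)+o(\la^2)=\big(c_*\eps+O(\eps^2)+o(1)\big)\la^2.
\]
Here $c_*=-\frac12\int\zeta\int\chi^2\int F\overline{H'}\ne0$, because $\int\chi^2\cos(\mu\phi)e^{-i\mu\phi}d\omega\to\frac12\int\chi^2$. Let $\vartheta\ge0$ be a bump function on $(2,3)$. Fixing $\eps$ small, we have $|\int\vartheta P\,dt|\ge c\la^2$ for large $\la$.

\vskip0.05in\noindent{\bf Step III}. Let $2\le t\le3$. For $r\le\frac32$ the function $w$ is negligible. For $r\ge\frac32$ we have $|\pa_\xi^2\Theta|\ge cK$, so van der Corput's lemma gives $|\pa^kw|\le C\la^k(\la/K)^{1/2}$. Interpolating with the $L^2$ bound, $\|\pa^kw\|_{p'}\le C\la^k(\la/K)^\delta$. Moving all derivatives in $\int\vartheta P\,dt$ off $v$, we obtain
\[
\sup_{2\le t\le3}\|v(t)\|_p\ge c(K/\la)^\delta.
\]
By the theorem of Peral and Miyachi, $\|u_0(t)\|_p\le C\la^{-\delta}$. So the same lower bound holds for $\cos(t\sqrt L)f$.

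On the other hand, $L^kf=(-\Delta)^kf$ for every $k$, since $V=0$ near ${\rm supp}\,f$. The moment inequality for fractional powers gives $\|(1+L)^{\sigma/2}f\|_p\le C\la^{\sigma-n\delta}$. Consequently
\[
\sup_{0\le t\le3}\|(1+L)^{-\sigma/2}\cos(t\sqrt L)\|_{L^p\to L^p}\ge cK^\delta\la^{(n-1)\delta-\sigma},
\]
which tends to infinity for $\sigma$ as in Theorem \ref{t2}.

To obtain a single operator, let $V_j$ correspond to $\la=2^j$, and set $a(x):=1+\sum_{j\ge j_0}V_j(x-20je_1)$ with $j_0$ large. By finite speed of propagation, each of the translated waves meets only its own grating during $0\le t\le3$. All the lower bounds thus hold for $L=-{\rm div}(a\nabla)$, and Theorem \ref{t2} is proved. \ep

\noindent{\it Remark}. We do not claim that the exponent in Theorem \ref{t2} is the exact loss for $C^{1,\beta}$ coefficients.

\end{document}
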